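# Negative K-theory of bounded t-structures: vanishing without chain conditions, and a converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Antieau, Gepner and Heller proved that a stable ∞-category with a bounded t-structure has $K_{-1}=0$, and has no negative K-theory if its heart is noetherian. We replace "noetherian" by a much weaker hypothesis: the heart has no infinite sequence of nonzero objects $x_i$ with $x_{i+1}\oplus x_{i+1}$ a subquotient of $x_i$. We also prove a converse to their first theorem. Over an algebraically closed field $k$, every $K(k)$-module with $\pi_{-1}=0$ is the K-theory of a category with a bounded t-structure, and even of a von Neumann regular $k$-algebra.

## 1. Introduction

Throughout, $K$ is nonconnective K-theory and indexing is homological. A *t-category* is a small stable ∞-category $E$ with a bounded t-structure. Its heart is $E^\heartsuit$. Abelian categories are small, and $K(A)=K(D^b(A))$.

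### Previously known results

* Antieau, Gepner and Heller [AGH], extending Schlichting [S], proved that $K_{-1}(E)=0$ for every t-category. If $E^\heartsuit$ is noetherian, they proved that $K_{<0}(E)=0$ and $K(E^\heartsuit)\simeq K(E)$. The artinian case follows by duality. The stably coherent case is also known; see [AGH, §3.5] and [BL, §3.4].
* Neeman [N] constructed an abelian category with $K_{-2}\neq0$. Ramzi, Sosnilo and Winges [RSW1] showed that $K(E^\heartsuit)\to K(E)$ need not be an equivalence. They also showed that every spectrum is the K-theory of some stable ∞-category, with no t-structure required.
* Efimov [E2] proved that $K_j(E^\heartsuit)\to K_j(E)$ is always bijective for $j\ge-2$, and that this can fail for $j=-3$. He also proved the theorem of the heart for homotopy K-theory.

We address two remaining questions: how far the noetherian hypothesis can be weakened, and what $K(E)$ can be without any hypothesis.

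### New results

A *doubling sequence* in an abelian category is an infinite sequence $x_0,x_1,\dots$ of nonzero objects such that $x_{i+1}\oplus x_{i+1}$ is a subquotient of $x_i$ for all $i$.

**Theorem A.** *Let $E$ be a t-category whose heart has no doubling sequence. Then $K_{-n}(E)=0$ for all $n\geq1$, and $K(E^\heartsuit)\to K(E)$ is an equivalence.*

The hypothesis is self-dual. It holds in both of the following situations.

1. **No object has a chain of subobjects of order type $\mathbb Q$.** This includes noetherian and artinian hearts. To see the implication, take a doubling sequence and subobjects $a\subset b\subset x_0$ with $x_i$ a subquotient of $b/a$. There is $a\subset c\subset b$ with $x_{i+1}$ a subquotient of both $c/a$ and $b/c$. Repeated bisection gives a dense chain.
2. **Every object has a finite filtration whose factors have distributive subobject lattices** (see §3). Dense chains are allowed here. An example is the category of finitely presented right modules over a right coherent ring that is a direct sum of uniserial or distributive right ideals. The ring may be noncommutative and may have zero divisors.

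Case 1 alone could be deduced from [AGH] by transfinite localization. The general case rests on a new uniform bound for syzygies, Theorem 3.3.

**Theorem B.** *Let $k$ be an algebraically closed field and $M$ a $K(k)$-module spectrum. The following are equivalent.*

1. *$\pi_{-1}M=0$.*
2. *$M\simeq K(E)$ for a $k$-linear t-category $E$.*
3. *$M\simeq K(R)$ for a unital von Neumann regular $k$-algebra $R$.*

Call an abelian category *split* if all its short exact sequences split. The finitely generated projective modules over a von Neumann regular ring form such a category.

**Corollary 1.1.** *Let $(G_n)_{n\in\mathbb Z}$ be abelian groups with $G_{-1}=0$. Over any field there is a von Neumann regular algebra $R$ with $K_n(R)\cong G_n$ for all $n$.*

*Proof.* Let $k$ be an algebraic closure of the field. Apply Theorem B to $\bigoplus_n\Sigma^nHG_n$, viewed as a module through $K(k)\to H\mathbb Z$. ∎

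So the vanishing of $K_{-1}$ is the only restriction that a bounded t-structure places on the groups $K_n(E)$. Moreover, Schlichting's vanishing conjecture fails in every degree $\le-2$ even for split abelian categories. I know of no earlier example of a von Neumann regular ring with a nonzero negative K-group.

The two theorems also determine exactly which chain conditions imply vanishing. The noetherian theorem of [AGH] is the case $L=\mathbb N$ of the following statement.

**Corollary 1.2.** *For a linear order $L$, the following are equivalent.*

* *$K_{<0}(E)=0$ for every t-category $E$ such that no object of $E^\heartsuit$ has a chain of subobjects of type $L$.*
* *$L$ is countable.*

*Proof.* A countable $L$ embeds in $\mathbb Q$, so Theorem A applies. Conversely, a von Neumann regular ring is a filtered union of countable von Neumann regular subrings. By Corollary 1.1, some countable one has $K_{-2}\ne0$. All subobject lattices in its category of finitely generated projectives are countable. ∎

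One step in the proof of Theorem B is of independent interest.

**Theorem C.** *Let $k$ be any field and $E$ a $k$-linear t-category. There are a split $k$-linear abelian category $S$ and a conservative t-exact $k$-linear functor $E\to D^b(S)$ inducing an equivalence $K(E)\simeq K(S)$.*

The hypothesis of Theorem A is sufficient but not necessary, as the ring $\operatorname{colim}_n M_{2^n}(k)$ shows. Theorem B is claimed only for algebraically closed fields.

## 2. Quoted results

An *exact sequence* of idempotent complete stable ∞-categories is a Verdier sequence up to idempotent completion.

**(K1)** [BGT1, BGT2] The functor $K$ is lax symmetric monoidal, preserves filtered colimits, and sends exact sequences to fibre sequences. The universal finitary localizing invariant $U$ is symmetric monoidal, and $K(Y)\simeq\operatorname{map}(\mathbf 1,U(Y))$.

**(K2)** [AGH, Proposition 2.13, Corollary 2.14, Theorem 2.35] A t-category $E$ is idempotent complete and has $K_{-1}(E)=0$. Its t-structure extends to one on $\operatorname{Ind}E$ for which filtered colimits are t-exact.

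**(K3)** [AGH, §§3.2 and 3.4] For any small idempotent complete stable $E$, put $E[\mathbb Z^m]=\operatorname{Fun}(B\mathbb Z^m,\operatorname{Ind}E)^\omega$. Then $K_{j-1}(E)$ is a subquotient of $K_j(E[\mathbb Z])$. Hence $K_{-n}(E)$ is a subquotient of $K_{-1}(E[\mathbb Z^{n-1}])$.

**(K4)** [AGH, Proposition 2.20] Let $\mathcal S\subset E^\heartsuit$ be a Serre subcategory, and let $E_{\mathcal S}\subset E$ consist of the objects whose homotopy objects lie in $\mathcal S$. The Verdier quotient $E/E_{\mathcal S}$ is a t-category, and the quotient functor is t-exact.

The heart of this quotient is $E^\heartsuit/\mathcal S$. Indeed, the comparison functor is exact with zero kernel. Applying $\pi_0$ to objects and to roofs shows that it is essentially surjective and full.

**(K5)** [B] The map $K_j(E^\heartsuit)\to K_j(E)$ is bijective for $j\ge0$.

**(K6)** [BL, Theorem 1.3 and its proof] Let $F:E\to E'$ be an exact functor from a t-category to a small idempotent complete stable ∞-category. Suppose that $F$ is fully faithful on $E^\heartsuit$ and that its image generates $E'$ as a thick subcategory. Then $E'$ is a t-category, $F$ is t-exact, and $K_j(F)$ is bijective for $j\ge-1$. The subcategory $F(E^\heartsuit)\subset E'^\heartsuit$ is closed under subobjects and generates it under extensions.

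**(K7)** [BGT1, §9, in particular Theorem 9.53] For a connective ring spectrum $R$ there is a natural homology equivalence $BGL(R)\to\Omega^\infty\tau_{\ge1}K(R)$. For $j\le0$ we have $K_j(R)\cong K_j(\pi_0R)$. By Bass's theorem, these nonpositive groups are unchanged on dividing by a nilpotent ideal.

**(K8)** [RSW2, Theorem 1.5 and §2] The functor $U$ is essentially surjective. Fully faithful exact functors are stable under pushout among idempotent complete stable ∞-categories.

## 3. A uniform bound for syzygies

Let $A$ be an abelian category. Define the *multiplicity* of an object by
$$\mu(x)=\sup\{m: y^{\oplus m}\text{ is a subquotient of }x\text{ for some }y\ne0\},\qquad \mu(0)=0 .$$
For $y\neq 0$ the subobject lattice of $y\oplus y$ is not distributive. So an object with a distributive subobject lattice has $\mu\le1$.

A *breadth function* is a function $b:\operatorname{Ob}A\to\mathbb N\cup\{\infty\}$ with $b(0)=0$ such that:

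* $b(x')\le b(x)$ if $x'$ is a subquotient of $x$;
* $b(x)\le b(x')+b(x/x')$ if $x'\subset x$;
* $b(x\oplus y)=b(x)+b(y)$.

**Lemma 3.1.** *For every $z\neq0$ there is a breadth function $b$ with $b(z)\geq1$ and $b\le\mu$.*

*Proof.* By Zorn's lemma, choose a Serre subcategory $\mathfrak p$ maximal among those not containing $z$. Let $b(x)$ be the supremum of the $m$ for which $x$ has a subquotient $y_1\oplus\dots\oplus y_m$ with all $y_i\notin\mathfrak p$. Clearly $b(z)\ge1$, $b$ is monotone under subquotients, and $b(x\oplus y)\ge b(x)+b(y)$.

We prove subadditivity. A subquotient of $x$ is an extension of a subquotient of $x/x'$ by a subquotient of $x'$. It therefore suffices to show that $b(w')+b(w/w')\ge m$ whenever $w'\subset w=\bigoplus_{i=1}^m y_i$ and all $y_i\notin\mathfrak p$.

Write $y_J=\bigoplus_{j\in J}y_j$, and let $p_i$ be the projections. Choose $J$ maximal with $w'\cap y_J\in\mathfrak p$. The subobject $y_J/(w'\cap y_J)$ of $w/w'$ surjects onto $\bigoplus_{j\in J}y_j/p_j(w'\cap y_J)$. Hence $b(w/w')\ge|J|$. For $i\notin J$, maximality gives $y_i':=p_i(w'\cap(y_J\oplus y_i))\notin\mathfrak p$. The image of $w'$ in $w/y_J$ contains $\bigoplus_{i\notin J}y_i'$. Hence $b(w')\ge m-|J|$.

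It remains to prove $b\le\mu$. Let $y\notin\mathfrak p$. Consider the objects having a finite filtration whose factors lie in $\mathfrak p$ or are subquotients of $y$. They form a Serre subcategory strictly containing $\mathfrak p$, so it contains $z$. Thus each subquotient of $z$ outside $\mathfrak p$ has a subquotient outside $\mathfrak p$ in common with $y$. Apply this successively to $y_1,\dots,y_m\notin\mathfrak p$. We obtain a nonzero common subquotient $z'$ of all the $y_i$, and $z'^{\oplus m}$ is a subquotient of $\bigoplus y_i$. ∎

If $z^{\oplus m}$ is a subquotient of $x$, the function in the lemma has $b(x)\ge m$. So $\mu$ is a supremum of breadth functions, and is subadditive. In particular, **the objects of finite multiplicity form a Serre subcategory**. Every term of a doubling sequence has infinite multiplicity, which justifies case 2 of the introduction.

### Graded objects

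Fix $n\geq1$. Let $\operatorname{Gr}_n(A)$ be the abelian category of sequences $(M_d)_{d\in\mathbb Z}$ in $A$, zero for $d\ll0$, with commuting maps $t_1,\dots,t_n:M_d\to M_{d+1}$. Put $M(a)_d=M_{d+a}$.

We say that $M$ is *generated in degrees $\le e$* if $M_{d+1}=\sum_it_iM_d$ for all $d\ge e$. It is *finitely generated* if this holds for some $e$.

Greek letters denote monomials in the $t_i$, and $|\alpha|$ is the degree. For $x\in A$, define $x[t]$ by $x[t]_d=\bigoplus_{|\alpha|=d}x\alpha$.

The next lemma is a form of the finiteness of the set of monomial ideals with a given Hilbert function; compare [M].

**Lemma 3.2.** *Fix $r,a\geq0$. Let $X$ be the set of pairs $(u,w)$ of functions from monomials to $\{0,\dots,r\}$ such that*
$$u(\alpha\gamma)\le u(\alpha),\qquad w(\alpha\gamma)\ge w(\alpha),\qquad \sum_{|\alpha|=d}u(\alpha)=\sum_{|\alpha|=d+a}w(\alpha)\quad(d\ge0).$$
*There is $e=e(n,r,a)$ with the following property. For all $(u,w)\in X$, each monomial $\alpha$ has divisors $\alpha',\alpha''$ of degree $\le e$ with $u(\alpha')=u(\alpha)$ and $w(\alpha'')=w(\alpha)$.*

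*Proof.* For a single pair, such an $e\geq a$ exists by Dickson's lemma, applied to the sets $\{u\le j\}$ and $\{w\ge j\}$. Suppose $(u',w')\in X$ agrees with this pair in degrees $\le e$. Then $u'\le u$ and $w'\ge w$ everywhere, and the sum condition forces equality.

Thus $X$ is discrete in the product topology. It is also closed in a product of finite sets, hence compact. So $X$ is finite, and we take the largest $e$. ∎

**Theorem 3.3.** *Let $A$ be any abelian category, let $\mu(x),\mu(y)\le r$, and let $a\geq0$. The kernel of every morphism $f:x[t]\to y[t](a)$ in $\operatorname{Gr}_n(A)$ is generated in degrees $\le e(n,r,a)$.*

Uniform bounds of this kind were known for classes of commutative rings, including semihereditary rings and artinian rings of bounded length; see [A]. The proof below compares two counts of one Hilbert function. It was suggested by Nagata's comparison of the special and generic fibres over a valuation ring [Na].

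*Proof.* Fix a breadth function $b\le\mu$. It is finite on all objects that occur below. For $h:v\to v'$ put
$$\rho(h)=b(v')-b(\operatorname{coker}h),\qquad \lambda(h)=b(v)-b(\ker h).$$
Both numbers lie between $0$ and $b(\operatorname{im}h)$. For $h':v'\to v''$ there are exact sequences
$$v'\to v''\oplus\operatorname{coker}h\to\operatorname{coker}h'h\to0,\qquad 0\to\ker h'h\to v\oplus\ker h'\to v'.$$
In each, $b$ of the middle term is at most the sum of $b$ of its two neighbours. This gives
$$\rho(h'h)\le\rho(h),\qquad\lambda(h'h)\le\lambda(h').\tag{1}$$

Consider any factorization $x[t]\twoheadrightarrow J\xrightarrow{g}y[t](a)$ of $f$. Order the monomials of each degree lexicographically.

For $|\alpha|=d$, let $J_{<\alpha}\subset J_d$ be the image of $\bigoplus_{\beta<\alpha}x\beta$. Put
$$u_J(\alpha)=\rho\big(x\alpha\to J_d/J_{<\alpha}\big).$$
For $|\alpha|=d+a$, let $J^{\le\alpha}\subset J_d$ be the preimage of $\bigoplus_{\beta\le\alpha}y\beta$. Put
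$$w_J(\alpha)=\lambda\big(J^{\le\alpha}\to y\big),$$
where the map takes the coefficient of $\alpha$. Both functions take values in $\{0,\dots,r\}$.

Multiplication by $\gamma$ sends $J_{<\alpha}$ into $J_{<\alpha\gamma}$. It also sends $J^{\le\alpha}$ into $J^{\le\alpha\gamma}$, preserving the relevant coefficient. By (1),
$$u_J(\alpha\gamma)\le u_J(\alpha),\qquad w_J(\alpha\gamma)\ge w_J(\alpha).\tag{2}$$
The sums over each degree telescope:
$$\sum_{|\alpha|=d}u_J(\alpha)=b(J_d),\qquad\sum_{|\alpha|=d+a}w_J(\alpha)=b(J_d)-b(\ker g_d).\tag{3}$$

Let $N=\ker f$ and $I=x[t]/N$. By (2) and (3), $(u_I,w_I)\in X$. Let $N'\subset N$ be generated by the $N_d$ with $d\le e$, and take $J=x[t]/N'$.

The objects $J$ and $I$ agree in degrees $\le e$, and so do their pairs of functions. Lemma 3.2 and (2) then give $u_J\le u_I$ and $w_J\ge w_I$ everywhere. By (3),
$$b\big((N/N')_d\big)=\sum_{|\alpha|=d}u_J(\alpha)-\sum_{|\alpha|=d+a}w_J(\alpha)\le\sum_{|\alpha|=d}u_I(\alpha)-\sum_{|\alpha|=d+a}w_I(\alpha)=0 .$$
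Since $e$ does not depend on $b$, Lemma 3.1 shows that $N=N'$. ∎

## 4. Proof of Theorem A

Call $A$ *graded coherent* if, for all $n\ge1$, $a\ge0$ and $x,y\in A$, every morphism $x[t]\to y[t](a)$ has a finitely generated kernel. By Theorem 3.3, this holds when all objects have finite multiplicity.

We first prove a graded version of the known result for stably coherent hearts.

**Proposition 4.1.** *If $A=E^\heartsuit$ is graded coherent, then $K_{<0}(E)=0$.*

*Proof.* Fix $n\geq1$. By (K2) and (K3), it suffices to construct a bounded t-structure on $E[\mathbb Z^{n-1}]$.

*Step 1: coherent objects.* Finitely generated objects of $\operatorname{Gr}_n(A)$ are closed under quotients and extensions, because $M\mapsto M/\sum t_iM$ is right exact. Call $M$ *coherent* if it is finitely generated and every map to it from a finitely generated object has a finitely generated kernel.

Coherent objects are closed under kernels, cokernels and extensions. For kernels and extensions this follows directly from the definition. For cokernels, let $M'\subset M$ be finitely generated with $M$ coherent, and let $L\to M/M'$ have finitely generated source. Its pullback to $M$ has finitely generated source and the same kernel.

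Each $y[t]$ is coherent. Indeed, let $L\to y[t]$ have finitely generated source. For $a\gg0$, its kernel is, in degrees $\ge a$, a quotient of the kernel of $L_a[t](-a)\to y[t]$.

*Step 2: graded perfect objects.* Let $\Gamma$ be the category with object set $\mathbb Z$ whose morphisms $d\to d'$ are the monomials of degree $d'-d$. Give $\mathcal G=\operatorname{Fun}(\Gamma,\operatorname{Ind}E)$ the pointwise t-structure. It is compactly generated by the objects $x[t](-a)$ with $x\in E$, which corepresent $M\mapsto\operatorname{map}(x,M_a)$.

Let $\mathcal G^c$ consist of the t-bounded $M$ such that all $M_d$ lie in $E$, $M_d=0$ for $d\ll0$, and all $\pi_iM$ are coherent. By Step 1, this subcategory is thick, is closed under truncations, and contains $\mathcal G^\omega$. We claim that $\mathcal G^c=\mathcal G^\omega$.

Let $Q(M)$ be the Koszul object, obtained by successively taking the cofibres of $t_1,\dots,t_n$. For $M\in\mathcal G^c$, the homotopy objects of $Q(M)$ are finitely generated, and each $t_i$ acts nilpotently on them. So $Q(M)_d\neq0$ for only finitely many $d$. We induct on the number of these $d$.

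If $M\ne0$, let $a$ be least with $M_a\ne0$. Then $Q(M)_a\simeq M_a\neq 0$. Let $M'$ be the cofibre of $M_a[t](-a)\to M$. The Koszul object of the source is $M_a$, concentrated in degree $a$. Thus $Q(M')_a=0$ and $Q(M')_d\simeq Q(M)_d$ for $d\ne a$. By induction $M'$ is compact, and hence so is $M$.

*Step 3: inverting the variables.* Define $\Gamma'$ in the same way using Laurent monomials, so that $\Gamma'\simeq B\mathbb Z^{n-1}$. Let $j:\Gamma\to\Gamma'$ be the inclusion. The left Kan extension $j_!$ is computed by colimits over the filtered poset $\mathbb Z^n$. Hence it is t-exact, and $j_!j^*\simeq\mathrm{id}$. It preserves compact objects because $j^*$ preserves colimits.

Let $Y\in E[\mathbb Z^{n-1}]$. Writing $j^*Y$ as a filtered colimit of compact objects shows that $Y$ is a retract of $j_!M$ for some compact $M$. By Step 2, $Y$ is bounded and its truncations are compact. ∎

**Lemma 4.2.** *If $A$ has no doubling sequence, then every nonzero Serre quotient $A/\mathcal S$ has an object of multiplicity $1$.*

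*Proof.* There is $x\notin\mathcal S$ with no subquotient $y\oplus y$ in $A$ such that $y\notin\mathcal S$. Otherwise we could construct a doubling sequence recursively.

Suppose that $x$ acquires such a subquotient in $A/\mathcal S$. By the description of subobjects and morphisms in a Serre quotient, $x$ has a subquotient $w_1/w_2$ in $A$, where $w_2\subset w_1\subset y\oplus y$ and both $w_2$ and $(y\oplus y)/w_1$ lie in $\mathcal S$.

Let $y_1\subset y$ be the intersection of the preimages of $w_1$ under the two inclusions. Let $y_2\subset y$ be the sum of the two projections of $w_2$. Then $y/y_1$ and $y_2$ lie in $\mathcal S$, so $y'=y_1/(y_1\cap y_2)$ does not. But $y'\oplus y'$ is a subquotient of $w_1/w_2$, a contradiction. ∎

**Proof of Theorem A.** Put $A=E^\heartsuit$. Since $K$ preserves filtered colimits, there is a Serre subcategory $\mathcal S\subset A$ maximal subject to $K_{<0}(E_{\mathcal S})=0$.

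Suppose $\mathcal S\ne A$. Let $\mathcal S'$ consist of the objects whose image in $A/\mathcal S$ has finite multiplicity. It is a Serre subcategory, and it strictly contains $\mathcal S$ by Lemma 4.2. By (K4), the t-category $E_{\mathcal S'}/E_{\mathcal S}$ has heart $\mathcal S'/\mathcal S$. By Theorem 3.3 and Proposition 4.1, its negative K-groups vanish. Localization gives $K_{<0}(E_{\mathcal S'})=0$, contradicting maximality.

Hence $K_{<0}(E)=0$. The same applies to $D^b(A)$, so (K5) gives the second assertion. ∎

The proof uses only that every nonzero Serre quotient of the heart has a nonzero graded coherent Serre subcategory. In that form it also contains the stably coherent case.

## 5. Splitting extensions without changing K-theory

Let $k$ be a field. Let $\mathrm{Cat}_k$ be the ∞-category of small idempotent complete $k$-linear stable ∞-categories, equivalently dg categories up to Morita equivalence. We regard $K$ as a functor from $\mathrm{Cat}_k$ to $K(k)$-modules.

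Call a $k$-linear exact functor between $k$-linear t-categories an *enlargement* if it is t-exact and conservative, and its image generates the target as a thick subcategory. A filtered colimit of t-categories along t-exact functors is a t-category, with the colimit of the hearts as its heart. So transfinite composites of enlargements are enlargements.

The following construction is in the spirit of Waldhausen's treatment of generalized free products [W].

**Proposition 5.1.** *Let $E$ be a $k$-linear t-category.*

*(a) Given $\eta:z\to\Sigma^nx$ with $x,z\in E^\heartsuit$ and $n\ge1$, there is an enlargement $E\to E'$ that kills $\eta$ and is an equivalence on $K$.*

*(b) Given $0\ne\xi\in K_0(E)$, there is an enlargement $E\to E'$ with a cofibre sequence $K(k)\xrightarrow{\xi}K(E)\to K(E')$.*

*Proof.* We begin with a general construction. Take $y\in E_{\ge0}$, nonzero $z_1,\dots,z_r\in E^\heartsuit$ with $r\geq1$, and a map $(\varphi_i):y\to\bigoplus z_i$ that is an epimorphism on $\pi_0$.

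Let $B\in\mathrm{Cat}_k$ be the category of triples $(V,u,\varphi:V\otimes y\to u)$ with $V\in\operatorname{Perf}(k)$ and $u\in E$. Put $\iota(u)=(0,u,0)$. By additivity, the two projections give $K(B)\simeq K(k)\oplus K(E)$.

Mapping spectra in $B$ are the fibres of
$$\operatorname{map}(V,V')\oplus\operatorname{map}(u,u')\to\operatorname{map}(V\otimes y,u').$$
Since $y$ is connective, $(\tau_{\ge0}V)\otimes y\to u$ lifts to $\tau_{\ge0}u$. These two facts show that $B$ has a componentwise bounded t-structure. Let $H$ be its heart.

Put $c_i=(k,z_i,\varphi_i)\in H$. A morphism $c_i\to c_j$ is a pair $(s\in k,\ a:z_i\to z_j)$ with $a\varphi_i=s\varphi_j$. The epimorphism assumption gives
$$\operatorname{End}(c_i)=k,\qquad\operatorname{Hom}(c_i,c_j)=0\ \ (i\ne j),\qquad\operatorname{Hom}(c_i,\iota u)=0\ \ (u\in E^\heartsuit).\tag{4}$$

*A torsion pair.* Put
$$\mathcal F=\{h\in H:\operatorname{Hom}(c_i,h)=0\text{ for all }i\},\qquad\mathcal T=\{h\in H:\operatorname{Hom}(h,\mathcal F)=0\}.$$
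By (4), the image of a nonzero map $c_i\to h$ has nonzero $V$-component. Dividing by this image therefore lowers $\dim V$. After finitely many such steps we reach a quotient of $h$ in $\mathcal F$, with kernel in $\mathcal T$. So $(\mathcal T,\mathcal F)$ is a torsion pair.

By tilting [HRS, Proposition I.2.1], $B$ has a second bounded t-structure, with heart
$$H'=\{b:\pi_1b\in\mathcal F,\ \pi_0b\in\mathcal T,\ \pi_jb=0\text{ for }j\ne0,1\}.$$

*Each $c_i$ is simple in $H'$.* Let $s\subset c_i$ be a nonzero subobject in $H'$. The long exact sequence of homotopy objects gives $\pi_1s=0$, so $s\in\mathcal T$. Hence there is a nonzero map $c_j\to s$ for some $j$. Its composite with $s\subset c_i$ is nonzero, and so is an isomorphism by (4). Thus $s=c_i$.

*The quotient.* Let $\mathcal S\subset H'$ be the Serre subcategory of finite iterated extensions of the $c_i$. Using the second t-structure, put $E'=B/B_{\mathcal S}$. This is a t-category by (K4).

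We have $\Sigma\iota(E^\heartsuit)\subset\Sigma\mathcal F\subset H'$, whereas $\mathcal S\subset\mathcal T$. So, after shifting the t-structure of $E'$ by one, the functor $E\to E'$ is t-exact and conservative. It is an enlargement because $B$ is generated by $\iota(E)$ and $c_1$.

The objects $c_i$ define an equivalence $K(k)^r\simeq K(B_{\mathcal S})$. This follows from (K6) in nonnegative degrees and from Theorem A in negative degrees. Therefore
$$K(E')\simeq\operatorname{cofib}\big(K(k)^r\to K(k)\oplus K(E)\big),\qquad e_i\mapsto(1,[z_i]).\tag{5}$$

*Proof of (b).* Write $\xi=[z_1]-[z_2]$ with $z_1,z_2\in E^\heartsuit$ nonzero. Take $y=z_1\oplus z_2$ with its projections, and apply (5).

*Proof of (a).* We may assume $z\neq0$. Take $r=1$, $z_1=z$ and $y=\operatorname{fib}(\eta)$. By (5), $K(E)\simeq K(E')$.

Let $p=(k,y,\mathrm{id})\in B$. The fibre of the evident map $p\to c_1$ is $\iota(\Sigma^{n-1}x)$, and its map to $p$ factors as
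$$\iota(\Sigma^{n-1}x)\to\iota(y)\to p .$$
This composite becomes an equivalence in $E'$. So the fibre sequence $\Sigma^{n-1}x\to y\to z$ splits in $E'$, and $\eta$ becomes zero. ∎

**Proof of Theorem C.** Well-order all the maps $\eta$ as in (a). Kill them successively, taking colimits at limit ordinals. Repeat this whole process countably many times.

We obtain an enlargement $E\to E_\infty$ that is an equivalence on $K$. Its heart $S$ satisfies $\operatorname{Hom}(z,\Sigma^nx)=0$ for all $n\neq0$ and $x,z\in S$. So $S$ is split. It generates $E_\infty$ and its mapping complexes are concentrated in degree zero. Hence $E_\infty\simeq\operatorname{Perf}(S)\simeq D^b(S)$. ∎

**Corollary 5.2.** *Let $E$ be a $k$-linear t-category with $K(E)\simeq M\oplus F$, where $F$ is a direct sum of copies of $K(k)$. Then $M\simeq K(R)$ for a unital von Neumann regular $k$-algebra $R$.*

*Proof.* We first reduce to the case where $E$ has a single thick generator. Take $S$ as in Theorem C. For each finite set $X$ of its objects, $S_X=\operatorname{End}(\bigoplus_{x\in X}x)$ is von Neumann regular. The unitalization $R_0$ of $\bigcup_XS_X$ is a filtered union of the rings $k\times S_X$. So $R_0$ is von Neumann regular, and $K(R_0)\simeq K(k)\oplus K(S)$. Replace $E$ by $\operatorname{Perf}(R_0)$ and $F$ by $F\oplus K(k)$.

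Well-order a basis $(\xi_i)$ of $F$, and apply Proposition 5.1(b) successively to the images of its elements. By induction, the K-groups at stage $i$ are $K_*(E)/\bigoplus_{j<i}K_*(k)\xi_j$. At the end we have an enlargement $E\to E'$ for which $M\to K(E')$ is an equivalence.

Now apply the construction of Theorem C to $E'$. The result still has a single thick generator. The sum $g$ of the homotopy objects of that generator is also a generator. So the category is $\operatorname{Perf}(R)$ for $R=\operatorname{End}(g)$. This ring is von Neumann regular because the heart is split. ∎

## 6. Proof of Theorem B

The implication (3)⇒(2) is clear, and (2)⇒(1) is (K2). For (1)⇒(3), Corollary 5.2 reduces us to realizing $M$ up to a free summand.

We will start from a category $C$ with $K(C)\simeq\Sigma^2M$ and construct exact sequences
$$T\to D\to C,\qquad N\to P\to T.$$
Here $K(D)$ and $K(P)$ will be free, and $N$ will be a t-category. A *free* module means a direct sum of unshifted copies of $K(k)$.

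### 6.1. Free algebras

For $C\in\mathrm{Cat}_k$ and a $k$-algebra $\Lambda$, write $C_\Lambda=C\otimes_k\operatorname{Perf}(\Lambda)$. Call $C$ *good* if $K(C)\to K(C_\Lambda)$ is an equivalence for every free associative algebra $\Lambda=k\langle t_1,\dots,t_n\rangle$.

Tensor products preserve colimits and exact sequences. So goodness is preserved by filtered colimits, and satisfies two-out-of-three in exact sequences.

The next lemma is a categorical form of theorems of Gersten [G] and Waldhausen [W].

**Lemma 6.1.** *Let $E$ be a $k$-linear t-category and $\Lambda=k\langle t_1,\dots,t_n\rangle$. The cofibre of $K(E)\to K(E_\Lambda)$ has no homotopy in degrees $\geq0$. Moreover, $\operatorname{Perf}(k)$ is good.*

*Proof.* Let $Q$ be the path algebra of the quiver with two vertices and $n+1$ parallel arrows. The arrows give maps $a_0,\dots,a_n:p_0\to p_1$ between the indecomposable projectives. The cofibre $c$ of $a_0$ is a module with $\operatorname{End}(c)=k$. Write $\langle c\rangle$ for the thick subcategory it generates.

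A representation of the quiver in $D(k)$ with $a_0$ invertible is the same as an object of $D(k)$ with $n$ endomorphisms. So there is an exact sequence
$$\langle c\rangle\to\operatorname{Perf}(Q)\to\operatorname{Perf}(\Lambda),\qquad p_0\mapsto\Lambda.$$
Tensor it with $E$. By additivity, the objects $p_0$ and $c$ identify $K(E_Q)$ with $K(E)^2$. Hence the map $K(E)\to K(E\otimes_k\langle c\rangle)$ induced by $u\mapsto u\otimes c$ is split injective, and
$$\operatorname{cofib}\big(K(E)\to K(E_\Lambda)\big)\simeq\Sigma\operatorname{cofib}\big(K(E)\to K(E\otimes_k\langle c\rangle)\big).$$

The derived endomorphism algebra of $c$ is coconnective with $\pi_0=k$. So $u\mapsto u\otimes c$ is fully faithful on $E^\heartsuit$, and its image generates. Now (K6) gives the first claim.

For $E=\operatorname{Perf}(k)$, (K6) also shows that the heart of $\langle c\rangle$ has finite length. Its negative K-groups therefore vanish, which gives the second claim. ∎

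### 6.2. Realization without a t-structure

The following is a $k$-linear variant of the realization theorems in [RSW1, RSW2].

**Lemma 6.2.** *Every $K(k)$-module $L$ is equivalent to $K(C)$ for some good $C\in\mathrm{Cat}_k$.*

*Proof.* Given $f:X\to Y$ in $\mathrm{Cat}_k$, let $\operatorname{Cone}(f)$ be the pushout of $X\subset(\operatorname{Ind}X)^{\omega_1}$ along $f$. By (K8), localization and the Eilenberg swindle, $K(\operatorname{Cone}f)\simeq\operatorname{cofib}K(f)$. The same holds after tensoring with $\Lambda$. So cones of functors between good categories are good.

By (K8), choose stable ∞-categories $S_n$ with $U(S_n)\simeq\Sigma^n\mathbf 1$, for $n\in\mathbb Z$. Tensoring over the sphere gives natural $K(k)$-linear equivalences $K(X\otimes S_n)\simeq\Sigma^nK(X)$. In particular, tensoring with $S_n$ preserves goodness.

Let $C$ be good and let $\alpha\in K_n(C)$. Every class in $K_0$ of a stable ∞-category is the class of an object. So some object of $S_{-n}\otimes S_n$ represents an equivalence $\mathbf 1\simeq U(S_{-n}\otimes S_n)$. Tensoring with it gives a K-equivalence $C\to C\otimes S_{-n}\otimes S_n$.

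Under this equivalence, $\alpha$ is the $n$-fold suspension of a map $K(k)\to K(C\otimes S_{-n})$. That map is induced by a functor $g:\operatorname{Perf}(k)\to C\otimes S_{-n}$. Thus $C'=\operatorname{Cone}(g\otimes S_n)$ is good, and $C\to C'$ induces a cofibre sequence
$$\Sigma^nK(k)\xrightarrow{\alpha}K(C)\to K(C').$$

Now consider pairs $(C,\ K(C)\to L)$, starting with $C=0$. A class $\alpha$ and a nullhomotopy of its image in $L$ give an extension of the map to $K(C')$. This lets us kill any element of the kernel on homotopy groups. Taking $\alpha=0$ and varying the nullhomotopy lets us hit any element of $\pi_*L$. Do both for all elements by transfinite induction, and repeat countably many times. The colimit is good and has K-theory $L$. ∎

### 6.3. Two exact sequences

For a dg functor $\rho$, let $\rho^*$ and $\rho_*$ be extension and restriction of scalars on derived categories. Both preserve colimits. Write $h_x$ for a representable module.

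**Lemma 6.3.** *Let $\rho:\mathcal D\to\mathcal C$ be a dg functor that is surjective on objects. Let $N\subset\operatorname{Perf}\mathcal D$ be a thick subcategory killed by $\rho^*$. Suppose that the cofibre of each unit $h_x\to\rho_*\rho^*h_x$ lies in $\operatorname{Ind}N$. Then $N\to\operatorname{Perf}\mathcal D\to\operatorname{Perf}\mathcal C$ is exact.*

*Proof.* Passing to colimits, the cofibre of the unit lies in $\operatorname{Ind}N$ for every module. So $\ker\rho^*=\operatorname{Ind}N$, and $\rho^*$ inverts the unit. By a triangle identity, the counit is an equivalence on the image of $\rho^*$. That image generates, so the counit is always an equivalence. Thus $\rho^*$ is a localization with kernel $\operatorname{Ind}N$. Now pass to compact objects. ∎

Call $T\in\mathrm{Cat}_k$ *Hom-finite* if all morphism spaces in its homotopy category $hT$ are finite-dimensional. The next lemma uses a Rees construction. Directed resolutions of a similar kind are used by Efimov [E1].

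**Lemma 6.4.** *If $C$ is good, there is a good Hom-finite $T$ with $K(T)\simeq F_0\oplus\Sigma^{-1}K(C)$, where $F_0$ is free.*

*Proof.* Let $\mathcal C$ be a dg model for the full subcategory on the objects $x\oplus\Sigma x$ with $0\ne x\in C$. Then $\operatorname{Perf}\mathcal C\simeq C$, and every object of $\mathcal C$ has class zero in $K_0(C)$.

Define a dg category $\mathcal D$ as follows. Its objects are pairs $(c,I)$, where $c\in\mathcal C$ and $I$ is a finite set of homogeneous morphisms of $\mathcal C$. The complex $\mathcal D((c,I),(c',I'))$ is zero unless $I\subset I'$. In that case it is the span in $\mathcal C(c,c')$ of the composites of at most $|I'|-|I|$ morphisms of the form $f$ or $df$ with $f\in I'$. Identities count as empty composites. These spans are finite-dimensional subcomplexes and are closed under composition.

For $I=I'$, the complex is $k$ if $c=c'$ and zero otherwise. So every finite set of objects can be ordered into an exceptional collection. Put $D=\operatorname{Perf}\mathcal D$. By additivity and passage to filtered colimits,
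$$K(D_\Lambda)\simeq\bigoplus_{(c,I)}K(\Lambda)$$
for every $\Lambda$. Thus $D$ is good and Hom-finite, and $F_0=K(D)$ is free.

Let $\rho:\mathcal D\to\mathcal C$ forget $I$. Let $T\subset D$ be the thick subcategory generated by the cones of the maps $\mathrm{id}_c:(c,I)\to(c,I')$. The module $\rho_*h_c$ is the filtered union of the $h_{(c,I')}$. So Lemma 6.3 shows that $T\to D\to C$ is exact, and $T$ is good.

The map $F_0\to K(C)$ vanishes on a basis, so it is null. This gives the formula for $K(T)$. ∎

Next we recall the construction of Neeman [N], in the form given in [RSW1, §5]. Let $\mathcal T$ be a pretriangulated dg model of $T$. Let $\rho:\tau_{\ge0}\mathcal T\to\mathcal T$ be its connective cover, and put $P=\operatorname{Perf}(\tau_{\ge0}\mathcal T)$.

**Lemma 6.5.** *There is an exact sequence $N\to P\to T$ in $\mathrm{Cat}_k$ with $N$ a t-category.*

*Proof.* Since $hT$ has weak kernels, its finitely presented modules are closed under kernels, cokernels and extensions. Let $N$ consist of the $\tau_{\geq0}\mathcal T$-modules with finitely many nonzero homotopy modules, all finitely presented. It is a t-category.

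For a cofibre sequence $a\to b\to c$ in $T$, the total cofibre of $h_a\to h_b\to h_c$ is the discrete module $\operatorname{coker}(\pi_0h_b\to\pi_0h_c)$. Every finitely presented module has this form. So $N\subset P$ and $\rho^*N=0$.

The cofibre of $h_a\to\rho_*\rho^*h_a$ has homotopy modules $hT(-,\Sigma^ia)$ in degrees $-i$ for $i\geq1$, and no others. It is the colimit of its truncations $\tau_{\ge-m}$, which lie in $N$. Apply Lemma 6.3. ∎

### 6.4. The K-theory of $P$

**Proposition 6.6.** *If $k$ is algebraically closed and $T$ is good and Hom-finite, then $K(P)$ is free on the isomorphism classes of indecomposable objects of $hT$.*

*Proof.* The category $hT$ is Krull–Schmidt. For a finite set $X$ of pairwise nonisomorphic indecomposables, put $R_X=\tau_{\ge0}\operatorname{End}(\bigoplus_{x\in X}x)$. Then $P=\operatorname{colim}_X\operatorname{Perf}(R_X)$.

Since $k$ is algebraically closed, the quotient of $\pi_0R_X$ by its nilpotent radical is $k^X$. So there are algebra maps $k^X\to R_X\to k^X$ whose composite is the identity. For an ordinary $k$-algebra $\Lambda$ put
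$$\Phi_X(\Lambda)=\operatorname{cofib}\big(K(\Lambda^X)\to K(R_X\otimes\Lambda)\big),\qquad\Phi(\Lambda)=\operatorname{colim}_X\Phi_X(\Lambda).$$
Thus $\Phi(\Lambda)$ is the cofibre of $\bigoplus_xK(\Lambda)\to K(P_\Lambda)$, and we must show that $\Phi(k)=0$. By (K7), $\Phi_X(\Lambda)$ and $\Phi(\Lambda)$ have homotopy only in degrees $\ge1$.

*Step 1: $\Phi(k)\simeq\Phi(\Lambda)$ when $\Lambda$ is free on finitely many generators.* Both $\operatorname{Perf}(k)$ and $T$ are good. Hence
$$\operatorname{cofib}\big(\Phi(k)\to\Phi(\Lambda)\big)\simeq\operatorname{cofib}\big(K(P)\to K(P_\Lambda)\big)\simeq\operatorname{cofib}\big(K(N)\to K(N_\Lambda)\big).$$
The first spectrum has homotopy only in positive degrees. By Lemma 6.1, the last has homotopy only in negative degrees. So all three vanish.

*Step 2: a simplicial resolution of the zero ring.* Let
$$\Lambda_n=k\langle t_0,\dots,t_n\rangle/(t_0+\dots+t_n-1),$$
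with the usual face and degeneracy maps of algebraic simplices. Each $\Lambda_n$ is free on $n$ generators. The element $t_0\in\Lambda_1$ has faces $0$ and $1$, so the unit of the ring $\pi_*|\Lambda_\bullet|$ is zero. Thus $|\Lambda_\bullet|\simeq0$.

We claim that $|\Phi_X(\Lambda_\bullet)|=0$. The argument is the one for nil-invariance of homotopy K-theory [We, LT]. Write $R_X=k^X\oplus I$ as complexes, where $I$ is the kernel of the augmentation. The complex $I$ is connective, and $\pi_0I$ is a nilpotent ideal. So a matrix over $\pi_0(R_X\otimes\Lambda_n)$ is invertible exactly when its image over $\Lambda_n^X$ is. As simplicial spaces,
$$GL_m(R_X\otimes\Lambda_\bullet)\simeq GL_m(\Lambda_\bullet^X)\times\Omega^\infty M_m(I\otimes\Lambda_\bullet).$$
The functor $\Omega^\infty$ preserves geometric realizations of connective spectra, so the second factor has contractible realization. Therefore
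$$|BGL(R_X\otimes\Lambda_\bullet)|\to|BGL(\Lambda_\bullet^X)|$$
is an equivalence.

By (K7), the map $|\tau_{\ge1}K(R_X\otimes\Lambda_\bullet)|\to|\tau_{\ge1}K(\Lambda_\bullet^X)|$ induces a homology equivalence of connected infinite loop spaces. It is therefore an equivalence. Its fibre is $|\Phi_X(\Lambda_\bullet)|$, which proves the claim.

The two steps together give $\Phi(k)\simeq|\Phi(\Lambda_\bullet)|=0$. ∎

### 6.5. Conclusion

Let $\pi_{-1}M=0$. By Lemma 6.2, choose a good $C$ with $K(C)\simeq\Sigma^2M$. By Lemma 6.4, there is a good Hom-finite $T$ with $K(T)\simeq F_0\oplus\Sigma M$. Lemma 6.5 and Proposition 6.6 give a $k$-linear t-category $N$ and a fibre sequence
$$K(N)\to F_1\to F_0\oplus\Sigma M$$
with $F_0$ and $F_1$ free.

The component $F_1\to\Sigma M$ is null, because $\pi_0\Sigma M=\pi_{-1}M=0$. The component $F_1\to F_0$ is surjective on $\pi_0$, because $K_0(T)$ is generated by the classes of indecomposables. A surjection of free abelian groups splits and has free kernel. So, after a change of basis, $F_1\to F_0$ is a projection $F_0\oplus F\to F_0$ with $F$ free.

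Hence $K(N)\simeq M\oplus F$. Corollary 5.2 now gives a unital von Neumann regular $k$-algebra $R$ with $K(R)\simeq M$. This proves Theorem B. ∎
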